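\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\ba}{\mathbf a}
\newcommand{\Mon}{\mathcal M}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}

\title{A rank theorem for the digits of algebraic numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(a_n)$ be the sequence of digits of an irrational algebraic number in an integer base. We prove that its $m$ subsequences $(a_{mn+r})_{n\geq 0}$, $0\leq r<m$, span a space of dimension $\gg (m/\log m)^{1/4}$. This is a polynomial form of Cobham's conjecture on automatic numbers, which was proved by B.~Adamczewski and Y.~Bugeaud. It determines, up to a factor $4$, the memory needed to compute $a_n$ while reading $n$ from its least significant digit. It also proves the analogue of Cobham's conjecture in the rational bases $p/q$ with $p>q^4$. The underlying inequality further shows that an irrational algebraic number uses $\gg(\log b/\log\log b)^{1/4}$ distinct digits in base $b$, and gives the transcendence of certain series $\sum b^{-n_k}$ with $n_k$ as small as $k(\log k)^{1+\varepsilon}$. The proof is effective. It uses neither the Subspace Theorem nor any functional equation.
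\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of the main results}

This article measures how far the digits of an irrational algebraic number are from being generated by a finite automaton. We begin with the classical background.

Following \'E.~Borel \cite{Bor50}, one expects every real irrational algebraic number to be normal in every base. J.~Hartmanis and R.~Stearns \cite{HS65} asked how hard the digits of such a number are to compute, and A.~Cobham \cite{Cob68} predicted that no finite automaton can produce them. Let us call a sequence $\ba=(a_n)_{n\geq0}$ \emph{stammering} if there are $\varepsilon>0$ and infinitely many $N$ such that the block $(a_n)_{(1-\varepsilon)N\leq n\leq N}$ also occurs at an earlier position in $\ba$.

\begin{theo}[B.~Adamczewski, Y.~Bugeaud, F.~Luca \cite{ABL04,AB07}]\label{thm:AB}
The sequence of base-$b$ digits of an irrational algebraic number is not stammering. In particular, it is not automatic.
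\end{theo}

The proof rests on the Subspace Theorem. A second proof of the last assertion, by Mahler's method, follows from \cite{Phi15,AF17}. The known quantitative forms of Theorem~\ref{thm:AB} gain a power of a logarithm. If $p(n)$ is the number of blocks of length $n$ in the expansion, then $\limsup p(n)/(n(\log n)^\eta)=\infty$ for $\eta<1/11$, by Y.~Bugeaud and J.-H.~Evertse \cite{BE08}. A recent preprint of R.~Stephan \cite{Ste26} raises this exponent to $1/4$.

B.~Adamczewski, J.~Cassaigne and M.~Le~Gonidec \cite{ACL20} went on to machines with unbounded memory which read the base-$k$ expansion of $n$ and output $a_n$. Their machines start from the \emph{most} significant digit. If two positive integers lead such a machine to the same configuration, then $\ba$ is stammering, so Theorem~\ref{thm:AB} applies. As they point out, the direction of reading is irrelevant for finite automata but matters for more powerful machines. For a machine starting from the \emph{least} significant digit, equal configurations give two equal subsequences along arithmetic progressions, rather than two equal blocks. This leaves the following problem, which to our knowledge has remained open.

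\medskip
\noindent\textbf{Problem.} \emph{Can the $n$th digit of an irrational algebraic number be computed with $o(\log n)$ bits of memory, reading $n$ from its least significant digit? Or must the number of distinct sequences $(a_{k^jn+r})_{n\geq 0}$, $0\leq r<k^j$, grow exponentially with $j$?}
\medskip

These sequences form the $k$-kernel of $\ba$, which is finite exactly when $\ba$ is $k$-automatic \cite{AS03}. We show that the growth is always exponential.

\subsection{The Rank Theorem}

\begin{defi}
The \emph{sections} of $\ba=(a_n)_{n\geq0}\in\Z^{\Z_{\geq0}}$ modulo $m$ are the sequences $(a_{mn+r})_{n\geq0}$, $0\leq r<m$. We write $\rk_m(\ba)$ for the dimension of the $\Q$-vector space that they span.
\end{defi}

If $\ba$ is the expansion of a normal number, then $\rk_m(\ba)=m$. For an irrational algebraic number, Theorem~\ref{thm:AB} gives $\rk_m(\ba)\to\infty$, with no rate. Indeed, if $\rk_m(\ba)\leq K$, the blocks $(a_{mn},\dots,a_{mn+m-1})$ take at most $b^K$ values.

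\begin{theo}[Rank Theorem]\label{thm:rank}
Let $b\geq2$ be an integer and let $\ba$ be a bounded sequence of integers such that $\xi=\sum_{n\geq0}a_nb^{-n}$ is algebraic of degree $d\geq2$. Then, for all large enough $m$,
$$
\rk_m(\ba)\geq c(d)\left(\frac{m\log b}{\log m}\right)^{1/4},
$$
where $c(d)>0$ depends only on $d$. Both $c(d)$ and the threshold for $m$ are effectively computable.
\end{theo}

This solves the Problem.

\begin{coro}\label{cor:memory}
Let $\ba$ be the sequence of base-$b$ digits of an irrational algebraic number and let $k\geq2$. Consider a deterministic automaton, possibly with infinitely many states, which outputs $a_n$ after reading the base-$k$ expansion of $n$ from its least significant digit. Then the words of length $j$ lead to $\gg(k^j/j)^{1/4}$ distinct states.

In particular, with this direction of reading, $\ba$ is computed by no one-way deterministic Turing machine working in space $o(\log n)$, and by no deterministic real-time machine with finitely many counters.
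\end{coro}

In other words, after reading $j$ digits the machine must hold $\frac14j\log_2k-O(\log j)$ bits. Storing the whole input takes $j\log_2k$ bits, so this is optimal up to a factor $4$.

\subsection{Transcendence results}

Let $p>q\geq1$ be integers. If they are coprime, the expansion of $n\geq1$ in the rational base $p/q$ is that of $\lfloor qn/p\rfloor$ followed by the digit $qn\bmod p$, the expansion of $0$ being empty \cite{AFS08}. A sequence is \emph{$p/q$-automatic} if a finite automaton computes $a_n$ from this expansion \cite{RS22}.

A \emph{$(p,q)$-Toeplitz word} \cite{CK97} is built from a pattern $w_0\cdots w_{p-1}$ with $q$ holes, $w_0$ not being one of them. One sets $a_{pn+r}=w_r$ if $w_r$ is a letter, and $a_{pn+r}=a_{qn+i}$ if $w_r$ is the $(i+1)$th hole. When $p$ and $q\geq2$ are coprime, such a word is either periodic or has block complexity of order $n^{\log p/\log(p/q)}$.

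\begin{coro}\label{cor:trans}
Let $b\geq2$ and $p>q^4$. Let $\ba$ be a bounded sequence of integers which is
\begin{enumerate}[label=\rm(\roman*)]
\item $p/q$-automatic, or
\item a $(p,q)$-Toeplitz word, or
\item supported on the integers whose base-$p$ digits lie in a given set of $q$ digits containing $0$.
\end{enumerate}
Then $\sum_{n\geq0}a_nb^{-n}$ is rational or transcendental.
\end{coro}

The case $q=1$ of (i) is Cobham's conjecture.

\subsection{The main inequality}

The results above come from the following statement, in which $H(\xi)$ is the largest absolute value of the coefficients of the minimal polynomial of $\xi$ over $\Z$.

\begin{theo}\label{thm:main}
For each $d\geq2$ there is an effectively computable $C(d)$ with the following property. Let $K\geq1$, $h\geq2$, $B\geq2$ and $\ell_1,\dots,\ell_K$ be integers, and let $S_1,\dots,S_K\in\Z[[z]]$ have coefficients of absolute value at most $h$. Assume that
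$$
\xi=\ell_1S_1(1/B)+\dots+\ell_KS_K(1/B)
$$
is algebraic of degree $d$, and that $B$, $H(\xi)$ and the $|\ell_i|$ are at most $e^h$. Then
$$
\log B\leq C(d)\,K^4\log(Kh).
$$
\end{theo}

We give two further consequences. K.~Mahler \cite{Mah84} asked whether the middle-third Cantor set contains an irrational algebraic number. More generally, one expects such a number to use all $b$ digits in each base $b$.

\begin{coro}\label{cor:digits}
Let $\xi\in(0,1)$ be algebraic of degree $d\geq2$. For every $b\geq\max(H(\xi),16)$, at least $c'(d)(\log b/\log\log b)^{1/4}$ distinct digits occur in the base-$b$ expansion of $\xi$, where $c'(d)>0$ depends only on $d$.
\end{coro}

P.~Erd\H{o}s asked whether $\sum2^{-n_k}$ is transcendental as soon as $\limsup n_k/k=\infty$; see \cite{EG80}. This is known when $\limsup\log n_k/\log k=\infty$; see \cite{Erd57,BBCP04}. Under a divisibility condition, much slower growth is enough.

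\begin{coro}\label{cor:gaps}
Let $1\leq n_1<n_2<\cdots$ be integers and set $g_k=\gcd(n_k,n_{k+1},\dots)$. If $\limsup g_k/\log n_k=\infty$, then $\sum_kb^{-n_k}$ is transcendental for every integer $b\geq2$.
\end{coro}

For example, fix $\varepsilon>0$ and take the integers $n\geq3$ divisible by the largest power of $2$ not exceeding $(\log n)^{1+\varepsilon}$. Then $n_k\asymp k(\log k)^{1+\varepsilon}$, and the corollary applies to every infinite subsequence.

\begin{rem}
The expected equality $\rk_m(\ba)=m$ is not proved here, and Corollary~\ref{cor:trans} does not reach the base $3/2$. Corollaries~\ref{cor:digits} and~\ref{cor:gaps} are partial results: the questions of Mahler and Erd\H{o}s remain open. We obtain no new bound for the block complexity $p(n)$ in a fixed base.
\end{rem}

\subsection{Organization of the paper}
Section~\ref{sec:notation} fixes the notation and Section~\ref{sec:sketch} outlines the argument. Section~\ref{sec:aux} contains three independent auxiliary results. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}, and the other statements are deduced from it in Section~\ref{sec:appl}. Section~\ref{sec:final} discusses sharpness and shows that the Rank Theorem applies to sequences beyond the reach of the earlier criteria.

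\section{Notation and carries}\label{sec:notation}

Throughout, $B\geq2$ is an integer and $x=1/B$. The norm $\|f\|$ of a polynomial, or of a vector of polynomials, is the sum of the absolute values of all its coefficients. For a series $f$ in $z$, we write $f_n$ for its coefficients, with $f_n=0$ if $n<0$, and $\ord f$ for its order at $z=0$.

\begin{lem}\label{lem:carry}
Let $f\in\Z[z]$.
\begin{enumerate}[label=\rm(\alph*)]
\item We have $|f(x)|\leq\|f\|B^{-\ord f}$.
\item If $0<\|f\|\leq B/2$, then $|f(x)|\geq B^{-\ord f-1}$.
\item The series of carries $g=f/(1-Bz)\in\Z[[z]]$ satisfies, for all $n\in\Z$,
$$
g_n=B^nf(x)-\sum_{i\geq1}f_{n+i}B^{-i}.
$$
\end{enumerate}
\end{lem}

\begin{proof}
Assertion (a) is clear. For (b), we have $|f(x)|\geq x^{\ord f}(1-\|f\|x)$. For (c), we have $g_n=\sum_{i\leq n}f_iB^{n-i}$.
\end{proof}

A subspace of $\Q^t$ of dimension $r$ projects injectively to some set of $r$ coordinates. It therefore contains at most $(2H+1)^r$ integer points with coordinates in $[-H,H]$. We use this without further comment.

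We write $X=(X_1,\dots,X_K)$ and $\nabla=(\partial/\partial X_1,\dots,\partial/\partial X_K)$. Given $0\leq c\leq K$ and $Q_1,\dots,Q_c\in\C[z,X]$, we set
$$
\Delta=\det(\partial Q_i/\partial X_k)_{1\leq i,k\leq c},
$$
with $\Delta=1$ if $c=0$. For $c<k\leq K$, we define $V_k\in\C[z,X]^K$ by requiring that, for every row vector $a$,
\begin{equation}\label{eq:Vk}
a\cdot V_k=\text{the minor on columns $1,\dots,c,k$ of }
\begin{pmatrix}\nabla Q_1\\ \vdots\\ \nabla Q_c\\ a\end{pmatrix}.
\end{equation}
Each coordinate of $V_k$ is zero or, up to sign, a $c\times c$ minor of the Jacobian matrix. Its $k$th coordinate is $\Delta$, and its other coordinates of index $>c$ vanish. Where $\Delta\neq0$, the $V_k$ form a basis of the kernel of the Jacobian matrix.

\section{Sketch of the proof of Theorem~\ref{thm:main}}\label{sec:sketch}

Write $S=(S_1,\dots,S_K)$ and $\ell=(\ell_1,\dots,\ell_K)$, and suppose that $B$ is very large. Call $Q\in\Z[z,X]$ a \emph{relation} if its degree and height are small and $Q(z,S(z))$ vanishes to very high order. Suppose we have $c$ relations with independent gradients at $S$. We prove two facts.
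\begin{enumerate}[label=(\roman*)]
\item Some tangent vector $v$ at $S$ to the variety defined by these relations is such that $\ell\cdot v(x)$ is not too small (Proposition~\ref{prop:tangent}).
\item For such a $v$, there is a relation whose derivative along $v$ does not vanish to high order (Proposition~\ref{prop:new}).
\end{enumerate}
Together they produce $c+1$ relations with independent gradients. When $c$ reaches $K$ there is no tangent vector left, which contradicts (i).

Fact (ii) uses that $\xi$ is algebraic, and comes from counting sequences of carries. Fact (i) uses that $\xi$ is irrational. If it failed, $\ell$ would lift to a polynomial vector $\lambda(z)$ that almost annihilates all tangent vectors. Then $\lambda\cdot S$ would be almost a critical value, hence almost an algebraic function of $z$. Having integer coefficients of moderate size, it would be almost rational, and $\xi$ would violate Liouville's inequality.

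Several ingredients have classical models. Carries are used in a related way in \cite{Erd57,BBCP04}. The comparison of dimensions in consecutive degrees goes back to C.~L.~Siegel \cite{Sie29}. Lifting numerical relations to functional ones is the theme of \cite{Phi15,AF17}, where it relies on Mahler equations.

\section{Three auxiliary results}\label{sec:aux}

\subsection{Lifting a linear relation}

\begin{lem}\label{lem:lift}
Let $h\geq2$, $M\geq1$ and $\Theta\geq0$ be integers with $(2hM)^{8K}\leq B$. Let $\ell\in\Z^K$ have coordinates of absolute value at most $B^h$. Let $\mathcal V\subset\Z[z]^K$ be such that
$$
\|v\|\leq M\quad\text{and}\quad|\ell\cdot v(x)|\leq B^{-\Theta}\qquad(v\in\mathcal V).
$$
Then there are an integer $\delta$ with $1\leq|\delta|\leq B^h$ and a vector $\lambda\in\Z[z]^K$ with $\deg\lambda\leq4h$ and $\|\lambda\|\leq B^{4h}$ such that
$$
\lambda(x)=\delta x^{4h}\ell\quad\text{and}\quad\ord(\lambda\cdot v)\geq\Theta\qquad(v\in\mathcal V).
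$$
\end{lem}

\begin{proof}
Set $s=4h$, so that $Ks\leq(2h)^{2K}\leq B^{1/4}$. For $v\in\mathcal V$, let $g^v=(\ell\cdot v)/(1-Bz)$. To each $v$ and each $n$ with $-s\leq n\leq\Theta-s$ we attach the pair
$$
(\mathbf w,\gamma)=\big((v_{n+1},\dots,v_{n+s}),\,g^v_n\big)\in\Z^{Ks}\times\Z,
$$
where $v_n\in\Z^K$ is the coefficient of $z^n$ in $v$. Consider the linear form $\psi(\mathbf w)=-\sum_{i=1}^sB^{-i}\ell\cdot v_{n+i}$ on $\Q^{Ks}$. Lemma~\ref{lem:carry}(c) gives
\begin{equation}\label{eq:window}
|\gamma|\leq B^h,\qquad|\gamma-\psi(\mathbf w)|\leq B^{-s}+MB^{h-s-1}\leq B^{-3h}.
\end{equation}

Choose pairs $(\mathbf w_i,\gamma_i)$, $1\leq i\leq r$, such that the $\mathbf w_i$ form a basis of the span of all the $\mathbf w$. Let $\delta$ be a nonzero $r\times r$ minor of the $\mathbf w_i$, with $\delta=1$ if $r=0$. By Cramer's rule, $\delta\mathbf w=\sum_i\alpha_i(\mathbf w)\mathbf w_i$ for every pair, where the $\alpha_i$ are fixed linear forms with integer coefficients. The numbers $\delta$ and $\alpha_i(\mathbf w)$, and the coefficients of the $\alpha_i$, are determinants whose rows have norm at most $M$. They are thus bounded by $M^{Ks}\leq B^{h/2}$.

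By \eqref{eq:window}, the integer $\delta\gamma-\sum_i\alpha_i(\mathbf w)\gamma_i$ has absolute value at most $(Ks+1)B^{h/2-3h}<1$, so it is zero. Hence there are $\mu_1,\dots,\mu_s\in\Z^K$, with coordinates bounded by $KsB^{3h/2}\leq B^{2h}$, such that
$$
\delta g^v_n=\sum_{i=1}^s\mu_i\cdot v_{n+i}\qquad(v\in\mathcal V,\ -s\leq n\leq\Theta-s).
$$
With $\mu=\sum_i\mu_iz^{s-i}$, this gives $\delta z^sg^v\equiv\mu\cdot v\pmod{z^\Theta}$. The vector $\lambda=\delta z^s\ell-(1-Bz)\mu$ has the required properties.
\end{proof}

\subsection{Approximate critical values}

The next lemma is a version, with a parameter and a degree bound, of the finiteness of generalized critical values proved by K.~Kurdyka, P.~Orro and S.~Simon \cite{KOS00}.

\begin{lem}\label{lem:sard}
Let $Q_1,\dots,Q_c,Y\in\C[z,X]$ have total degree at most $D$, where $D\geq 1$. Set $\pi_k=(\nabla Y\cdot V_k)/\Delta$ for $c<k\leq K$. There is a nonzero polynomial $\Phi$ in two variables, of total degree at most $((K+1)D)^{K+1}$, with the following property. If $t\geq0$ and $\widehat S\in\C[[z]]^K$ satisfy
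$$
Q_i(z,\widehat S)=0\ \ (i\leq c),\qquad\Delta(z,\widehat S)\neq0,\qquad\ord\pi_k(z,\widehat S)\geq t\ \ (k>c),
$$
then $\ord\Phi(z,Y(z,\widehat S))\geq t$.
\end{lem}

\begin{proof}
Let $U\subset\C^{1+K}$ be defined by $Q_1=\dots=Q_c=0$ and $\Delta\neq0$. Let $W$ be the Zariski closure of the image of $U$ under
$$
(z,X)\longmapsto(z,y,T)=\big(z,\,Y,\,(X_k\pi_k)_{k>c}\big).
$$
The graph of this map is defined, inside $\{\Delta\neq0\}$, by $K+1$ equations of degree at most $(K+1)D$. We use three standard facts on the degree of an affine algebraic set, understood as the sum of the degrees of its components \cite{Hei83}. It is at most the product of the degrees of defining equations; it does not increase on passing to the closure of a linear projection; and a set of degree $\delta$ is the zero set of polynomials of degree at most $\delta$. Thus $W$ is the zero set of polynomials of degree at most $((K+1)D)^{K+1}$.

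We claim that $W$ does not contain the plane $\{T=0\}$. Granting this, one of these polynomials $\Psi$ is such that $\Phi(z,y)=\Psi(z,y,0)$ is nonzero. By the Nullstellensatz, the identity $\Psi(z,Y,(X_k\pi_k)_k)=0$ holds at $(z,\widehat S)$. Reducing it modulo $z^t$ gives the lemma.

Suppose that the claim is false. Then the plane lies in the closure of the image of one irreducible component of $U$, with function field $F$. The coordinate ring of this closure is $R=\C[z,y,T]\subset F$. Its ideal $\mathfrak p=(T_k)_{k>c}$ has for quotient the polynomial ring in $z$ and $y$. So $z$ and $y$ are algebraically independent and $\C(z,y)\subset R_{\mathfrak p}$.

If $\mathfrak p\neq0$, some discrete valuation ring of $F$ dominates $R_{\mathfrak p}$ \cite[7.1.7]{EGA}. Its completion has a coefficient field $\kappa$ containing $\C(z,y)$. We get an embedding $F\subset\kappa((s))$ with all $T_k$ in $s\kappa[[s]]$. If $\mathfrak p=0$, the same holds with $\kappa=F$.

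Extend $\partial/\partial y$ from $\C(z,y)$ to a derivation $\partial$ of $\kappa$, and then coefficientwise to $\kappa((s))$. We have $\partial X_k\in X_k\kappa[[s]]$. The vector $\partial X$ lies in the kernel of the Jacobian matrix, so $\partial X=\sum_{k>c}(\partial X_k)V_k/\Delta$. Therefore
$$
1=\partial y=\nabla Y\cdot\partial X=\sum_{k>c}\pi_k\,\partial X_k\in\sum_{k>c}T_k\,\kappa[[s]]\subset s\kappa[[s]],
$$
a contradiction.
\end{proof}

\subsection{A finite form of Fatou's theorem}

P.~Fatou \cite{Fat06} showed that an algebraic series with integer coefficients converging in the unit disc is rational. We need a version with polynomial bounds. Our proof uses a contour deformation in the tradition of the P\'olya--Carlson theorem \cite{Car21}.

\begin{lem}\label{lem:fatou}
Let $A$ be an integer larger than a suitable absolute constant, and set $m=A^{20}$. Let $y\in\Z[z]$ with $\|y\|\leq e^A$. Assume that $\ord\Phi(z,y)\geq A^{100}$ for some nonzero complex polynomial $\Phi$ of total degree at most $A$. Then there is a nonzero $u\in\Z[z]$, of degree $<m$ and with coefficients in $\{0,\pm1\}$, such that $(uy)_n=0$ for $m^2\leq n\leq m^3$.
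\end{lem}

\begin{proof}
In this proof, implied constants are absolute.

\smallskip\noindent\textbf{Step 1: $y$ is close to a root of $\Phi$.}
The condition on $\Phi$ is a linear system in at most $A^2$ unknowns, with integer coefficients bounded by $e^{A^2}$. By Cramer's rule, we may assume that $\Phi$ has integer coefficients and $\|\Phi\|\leq e^{2A^4}$. We then replace $\Phi$ by a suitable irreducible factor over $\Z$. The usual inequalities for the Mahler measure show that the norm is multiplied by at most $4^A$. So we may assume that
$$
\Phi\text{ is irreducible},\qquad\|\Phi\|\leq e^{3A^4},\qquad\ord\Phi(z,y)\geq A^{99}.
$$
The last condition forces $\Phi$ to involve its second variable. Let $\phi$ and $\mathfrak d$ be its leading coefficient and discriminant in that variable. They are nonzero elements of $\Z[z]$, of degrees at most $A$ and $2A^2$. Let $Z$ be the set of zeros of $(z-1)\phi\,\mathfrak d$, so that $|Z|\leq3A^2$.

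Let $z$ be a point with $|z|\leq2$, at distance at least $1/m$ from $Z$. Then $|\phi(z)|\geq m^{-A}$ and $|\mathfrak d(z)|\geq m^{-2A^2}$. It follows that the roots of $\Phi(z,\cdot)$ have modulus at most $e^{4A^4}$ and are at least $e^{-A^7}$ apart. If moreover $|z|=\varrho:=1-m^{-3}$, then
$$
|\Phi(z,y(z))|\leq e^{4A^4}\varrho^{A^{99}}\leq e^{4A^4-A^{39}}.
$$
Hence $y(z)$ is within $e^{-A^{37}}$ of exactly one root.

\smallskip\noindent\textbf{Step 2: construction of $u$.}
Let $Z_0$ be the set of points of $Z$ within $3/m$ of the unit circle. Let $\beta\in Z_0$, and let $u$ have degree $<m$ and coefficients in $\{0,\pm1\}$. Then $|u|\leq me^{19}$ on the disc $|z-\beta|\leq16/m$, so
$$
u=\sum_{k\geq0}u_{\beta,k}\Big(\frac{m(z-\beta)}{16}\Big)^k\quad\text{with}\quad|u_{\beta,k}|\leq me^{19}.
$$
There are at most $3A^7$ numbers $u_{\beta,k}$ with $\beta\in Z_0$ and $k<A^5$. Locating each of them to within $4^{-A^5}$ leaves $e^{O(A^{12})}<2^m$ possibilities. Subtracting two polynomials with coefficients in $\{0,1\}$, we obtain $u\neq0$ for which all these numbers are at most $4^{-A^5}$ in modulus. Then
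\begin{equation}\label{eq:usmall}
|u(z)|\leq2(1+me^{19})4^{-A^5}\leq e^{-A^5}\quad\text{if }\operatorname{dist}(z,Z_0)\leq4/m.
\end{equation}

\smallskip\noindent\textbf{Step 3: moving the contour.}
Let $m^2\leq n\leq m^3$. We have
$$
(uy)_n=\frac1{2\pi i}\int_{|z|=\varrho}u(z)y(z)z^{-n-1}\,dz,
$$
and $|z|^{-n-1}\leq4$ for $|z|\geq\varrho$. Call an argument $\theta$ \emph{bad} if $\operatorname{dist}(e^{i\theta},Z)\leq3/m$. By \eqref{eq:usmall}, the bad arguments contribute $O(e^{A-A^5})$.

The other arguments form at most $3A^2$ arcs. For each such arc $I$, the closed sector
$$
\{re^{i\theta}\ :\ \varrho\leq r\leq1+1/m,\ \theta\in\overline I\}
$$
is at distance at least $2/m$ from $Z$. It is simply connected because $1\in Z$. The roots of $\Phi(z,\cdot)$ are therefore holomorphic near it. By Step~1 and continuity, a single root $\eta(z)$ is within $e^{-A^{37}}$ of $y(z)$ along the whole inner arc.

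Replacing $y$ by $\eta$ on this arc costs $O(me^{-A^{37}})$. We then move the path to the three other sides of the sector. By \eqref{eq:usmall}, the two radial sides contribute $O(e^{4A^4-A^5})$. The outer arc contributes $O(me^{4A^4}(1+1/m)^{-m^2})$. Summing over the arcs, we find that the integer $(uy)_n$ has modulus less than $1$ when $A$ is large.
\end{proof}

\section{The main inequality: proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{Parameters}

In this section, implied constants are effective and depend only on $d$. We fix a large integer $c_1=c_1(d)$ and set
$$
\Lambda=K\log(Kh),\quad A=(Kh)^{c_1K},\quad\Theta=A^{100},\quad t_j=(7K)^j\Theta,\quad N=3t_K.
$$
Thus $\log N=O(\Lambda)$. We argue by contradiction and assume that
\begin{equation}\label{eq:Blarge}
\log B\geq c_2K^3\Lambda,
\end{equation}
where $c_2=c_2(d)$ is chosen large after $c_1$.

From now on, $S_i$ denotes the given series truncated modulo $z^N$, so that $\|S_i\|\leq hN$. The number $\xi'=\ell\cdot S(x)$ satisfies
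\begin{equation}\label{eq:trunc}
|\xi-\xi'|\leq2Khe^hB^{-N}\leq B^{2h-N}.
\end{equation}
Let $P$ be the minimal polynomial of $\xi$ over $\Z$. Its discriminant is a nonzero integer, so $|P'(\xi)|\geq e^{-O(h)}$. For $c_1$ large, \eqref{eq:trunc} therefore gives
\begin{equation}\label{eq:P}
|P(\xi')|\leq B^{-2t_K}\quad\text{and}\quad|P'(\xi')|\geq B^{-\Theta/2}.
\end{equation}
We set $L=P(\ell\cdot X)\in\Z[X]$. Then $\|L\|\leq(d+1)K^de^{(d+1)h}\leq B^h$.

For $R\in\Q[z,X]$, we write $R^*=R(z,S(z))\in\Q[z]$. For $0\leq j\leq K$, consider the set of monomials
$$
\Mon_j=\{z^aX^\nu\ :\ 0\leq a<(j+1)h,\ |\nu|\leq jd\},
$$
and let $\rho_j$ be the rank of the linear map $R\mapsto R^*\bmod z^{t_j}$ on $\Q\Mon_j$. With $\Gamma=2^{d+2}$, we have $\rho_0=h$ and $\rho_K\leq|\Mon_K|\leq h\Gamma^K$. We can thus fix, for the rest of the proof, an index $j<K$ such that
\begin{equation}\label{eq:stable}
\rho_{j+1}\leq\Gamma\rho_j.
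\end{equation}

Set $M=Kd\,|\Mon_K|(hN)^{Kd}$. If $R\in\Z\Mon_K$ has coefficients bounded by $H$, then $R^*$ and the $(\partial R/\partial X_i)^*$ have norm at most $HM$. Finally, set
$$
H_0=(|\Mon_K|M)^{12\Gamma},\qquad M'=K\cdot K!\,(H_0M)^K.
$$
We have $\log M=O(K\Lambda)$ and $\log M'=O(K^2\Lambda)$. So \eqref{eq:Blarge} ensures that
\begin{equation}\label{eq:sizes}
(5M)^{4\Gamma}\leq B\quad\text{and}\quad(2hM')^{8K}\leq B.
\end{equation}

\begin{defi}
A \emph{relation} is a polynomial $Q\in\Z\Mon_{j+1}$ with coefficients bounded by $H_0$ such that $\ord Q^*\geq t_{j+1}$.
\end{defi}

\subsection{Finding a tangent vector}

\begin{prop}\label{prop:tangent}
Let $0\leq c\leq K$ and let $Q_1,\dots,Q_c$ be relations. Let $\omega$ be the least order of a $c\times c$ minor of the matrix $((\partial Q_i/\partial X_k)^*)$, and number the variables so that $\omega=\ord\Delta^*$. If $\omega\leq3Kt_j$, then $c<K$ and, for some $k>c$,
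$$
|\ell\cdot V_k^*(x)|\geq B^{-\omega-\Theta}.
$$
\end{prop}

\begin{proof}
Assume that there is no such $k$; this includes the case $c=K$. The vectors $v=z^{-\omega}V_k^*$, $k>c$, lie in $\Z[z]^K$. They satisfy $\|v\|\leq M'$ and $|\ell\cdot v(x)|\leq B^{-\Theta}$. By \eqref{eq:sizes}, Lemma~\ref{lem:lift} applies to them. It provides $\delta$ and $\lambda$ with
\begin{equation}\label{eq:lambda}
\lambda(x)=\delta x^{4h}\ell,\qquad\ord(\lambda\cdot V_k^*)\geq\omega+\Theta\quad(k>c).
\end{equation}
Set $Y=\lambda\cdot X$ and $y=Y^*$. Since $B\leq e^h$, we have $\|y\|\leq B^{4h+1}\leq e^A$.

\smallskip\noindent\textbf{Step 1: $y$ is almost algebraic.}
We have $t_{j+1}\geq2\omega+\Theta$. By Hensel's lemma, there is $\widehat S\in\Q[[z]]^K$ such that
$$
Q_i(z,\widehat S)=0\quad(i\leq c),\qquad\widehat S\equiv S\pmod{z^{\omega+\Theta}}.
$$
Then $\Delta(z,\widehat S)$ has order $\omega$. By \eqref{eq:lambda}, each $\pi_k=(\lambda\cdot V_k)/\Delta$ has order at least $\Theta$ at $(z,\widehat S)$. The polynomials $Q_i$ and $Y$ have total degree at most $D=(d+5)Kh$, and $((K+1)D)^{K+1}\leq A$ for $c_1$ large. Lemma~\ref{lem:sard} yields a nonzero $\Phi$ of degree at most $A$ with $\ord\Phi(z,Y(z,\widehat S))\geq\Theta$. Hence $\ord\Phi(z,y)\geq\Theta=A^{100}$.

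\smallskip\noindent\textbf{Step 2: $\xi$ is almost rational.}
Let $u$ and $m=A^{20}$ be given by Lemma~\ref{lem:fatou}. There is $f\in\Z[z]$ of degree $<m^2$ with $uy\equiv f\pmod{z^{m^3}}$. As $\|u\|\leq m\leq B/2$ and $y(x)=\delta x^{4h}\xi'$, Lemma~\ref{lem:carry} gives
$$
u(x)\neq0\quad\text{and}\quad|\delta x^{4h}u(x)\xi'-f(x)|\leq B^{4h+2-m^3}.
$$
The numbers $\alpha=B^{m^2}f(x)$ and $\beta=\delta B^{m^2-4h}u(x)$ are integers, and $1\leq|\beta|\leq B^{m^2}$. Using \eqref{eq:trunc}, we get
$$
|\beta\xi-\alpha|\leq B^{m^2+4h+2-m^3}+B^{m^2+2h-N}\leq B^{-m^3/2}.
$$
Since $\xi$ is irrational, Liouville's inequality gives
$$
|\beta\xi-\alpha|\geq e^{-O(h)}|\beta|^{1-d}\geq B^{-O(h)-dm^2},
$$
with an implied constant independent of $c_1$. This is a contradiction for $c_1$ large.
\end{proof}

\subsection{Finding a new relation}

\begin{prop}\label{prop:new}
Let $v\in\Z[z]^K$ with $\|v\|\leq B^{1/2}$. Assume that $|\ell\cdot v(x)|\geq B^{-\tau}$ for an integer $\tau$ with $0\leq\tau\leq4Kt_j$. Then there is a relation $Q$ such that
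$$
\ord\big(v\cdot(\nabla Q)^*\big)<\tau+2t_j.
$$
\end{prop}

\begin{proof}
Set $\tau'=\tau+2t_j$ and $\varphi(R)=v\cdot(\nabla R)^*$. Note that $M\leq B^{1/2}/2$ by \eqref{eq:sizes}.

\smallskip\noindent\textbf{Step 1: multiples of $L$.}
Choose $\rho_j$ monomials in $\Mon_j$ whose images under $R\mapsto R^*\bmod z^{t_j}$ are linearly independent. Let $\mathcal E$ be the set of their linear combinations with integer coefficients in $[0,B^{1/2}]$, so that $|\mathcal E|\geq B^{\rho_j/2}$. If $F$ is the difference of two distinct elements of $\mathcal E$, then $\ord F^*<t_j$ and $\|F^*\|\leq B/2$. By Lemma~\ref{lem:carry}(b),
\begin{equation}\label{eq:sep}
|F^*(x)|\geq B^{-t_j}.
\end{equation}

Let $E\in\mathcal E$. The polynomial $x^hE(x,X)L(X)$ has degree at most $(j+1)d$. Its coefficients lie in $x^{(j+2)h-1}\Z$ and have absolute value at most $2B^{1/2}<B$. Expanding them in base $B$, with their signs, we obtain $R_E\in\Z\Mon_{j+1}$ with coefficients bounded by $B$ such that
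\begin{equation}\label{eq:RE}
R_E(x,X)=x^hE(x,X)L(X).
\end{equation}

\smallskip\noindent\textbf{Step 2: there are few sequences of carries.}
We have $\|R_E^*\|\leq BM$. By \eqref{eq:P} and \eqref{eq:RE}, we also have $|R_E^*(x)|\leq B^{-2t_K}$. By Lemma~\ref{lem:carry}(c), the first $t_{j+1}$ coefficients of $R_E^*/(1-Bz)$ are therefore integers bounded by $2M$.

As $E$ varies, the vector of these coefficients stays in a fixed space of dimension $\rho_{j+1}$. By \eqref{eq:stable} and \eqref{eq:sizes}, it takes at most $(5M)^{\Gamma\rho_j}\leq B^{\rho_j/4}$ values. So there is a subset $\mathcal E'\subset\mathcal E$ with $|\mathcal E'|\geq B^{\rho_j/4}$ on which $R_E^*\bmod z^{t_{j+1}}$ is constant.

\smallskip\noindent\textbf{Step 3: the derivatives along $v$ are distinct.}
Let $E\neq E'$ be in $\mathcal E$, and set $F=E-E'$ and $R=R_E-R_{E'}$. Differentiating \eqref{eq:RE} with respect to $X$, we find
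$$
\varphi(R)(x)=x^h\Big(F^*(x)\,P'(\xi')\,\ell\cdot v(x)+P(\xi')\,\varphi(F)(x)\Big).
$$
By \eqref{eq:P} and \eqref{eq:sep}, the first term in the parentheses has modulus at least $B^{-t_j-\Theta/2-\tau}$, which is at least $B^{-t_K}$. The second has modulus at most $B^{2-2t_K}$. Since $h+3\leq\Theta/2$ and $\Theta\leq t_j$, we obtain
$$
|\varphi(R)(x)|\geq\tfrac12B^{-h-t_j-\Theta/2-\tau}>B^{2-\tau'}.
$$
On the other hand, $\|\varphi(R)\|\leq B^{1/2}\cdot2BM\leq B^2$. Lemma~\ref{lem:carry}(a) shows that $\ord\varphi(R)<\tau'$.

\smallskip\noindent\textbf{Step 4: reducing the height.}
Let $\mathcal N$ be the space of $R\in\Q\Mon_{j+1}$ with $\ord R^*\geq t_{j+1}$. Fix $E'\in\mathcal E'$. By Step~2, the polynomials $R_E-R_{E'}$, $E\in\mathcal E'$, lie in $\mathcal N$. By Step~3, their images under $\varphi$ modulo $z^{\tau'}$ are distinct integer points with coordinates bounded by $B^2$. As $2B^2+1\leq B^3$, the space $\varphi(\mathcal N)\bmod z^{\tau'}$ has dimension at least $\rho_j/12$. Consequently, the rank $\rho'$ of the linear map
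$$
\Psi:R\longmapsto\big(R^*\bmod z^{t_{j+1}},\ \varphi(R)\bmod z^{\tau'}\big)
$$
on $\Q\Mon_{j+1}$ satisfies
$$
\rho'\geq\rho_{j+1}+\frac{\rho_j}{12}\geq\Big(1+\frac1{12\Gamma}\Big)\rho_{j+1}.
$$

Choose $\rho'$ monomials in $\Mon_{j+1}$ with linearly independent images under $\Psi$. For a linear combination $Q$ of these, the condition $\ord Q^*\geq t_{j+1}$ is a system of rank at most $\rho_{j+1}$, with integer coefficients bounded by $M$. By Siegel's lemma, it has a nonzero integer solution bounded by
$$
(\rho'M)^{\rho_{j+1}/(\rho'-\rho_{j+1})}\leq H_0.
$$
This $Q$ is a relation. Since $\Psi(Q)\neq0$, we have $\ord\varphi(Q)<\tau'$.
\end{proof}

\subsection{End of the proof}

We show by induction on $c\in\{0,\dots,K\}$ that there are relations $Q_1,\dots,Q_c$ for which the number $\omega$ of Proposition~\ref{prop:tangent} is at most $3ct_j$.

\smallskip\noindent\textbf{Base case $c=0$.} Here $\Delta=1$ and $\omega=0$.

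\smallskip\noindent\textbf{Inductive step.} Let $c<K$ and let $Q_1,\dots,Q_c$ be given. Proposition~\ref{prop:tangent} provides $k>c$ such that $v=V_k^*$ satisfies $|\ell\cdot v(x)|\geq B^{-\tau}$, where $\tau=\omega+\Theta\leq(3c+1)t_j$. Moreover, $\|v\|\leq M'\leq B^{1/2}$. Proposition~\ref{prop:new} then gives a relation $Q_{c+1}$ such that $v\cdot(\nabla Q_{c+1})^*$ has order less than $3(c+1)t_j$. By \eqref{eq:Vk}, this polynomial is a $(c+1)\times(c+1)$ minor of the Jacobian matrix of $Q_1,\dots,Q_{c+1}$ at $S$, as required.

\smallskip
The case $c=K$ contradicts Proposition~\ref{prop:tangent}. So \eqref{eq:Blarge} is false, and Theorem~\ref{thm:main} holds with $C(d)=c_2$. \qed

\section{Proof of the Rank Theorem and of the corollaries}\label{sec:appl}

\subsection{Proof of Theorem~\ref{thm:rank}}
Let $a$ be a bound for the $|a_n|$, let $K=\rk_m(\ba)$, so that $1\leq K\leq m$, and let $B=b^m$. Among the series $f_r=\sum_na_{mn+r}z^n$, $0\leq r<m$, choose a basis $S_1,\dots,S_K$ of their span. By Cramer's rule, there are integers $\delta\neq0$ and $c_{r,i}$, bounded by $(Ka)^K$, such that $\delta f_r=\sum_ic_{r,i}S_i$. Then
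$$
\delta B\xi=\sum_{i=1}^K\ell_iS_i(1/B)\quad\text{with}\quad\ell_i=\sum_{r=0}^{m-1}c_{r,i}b^{m-r}.
$$
The logarithms of $B$, of $H(\delta B\xi)$ and of $\max_i|\ell_i|$ are $O(m\log m)$, with an effective constant depending on $a$, $b$ and $\xi$. For large $m$, Theorem~\ref{thm:main} thus applies with $h=m^2$. It gives $m\log b\leq3C(d)K^4\log m$. \qed

\subsection{Proof of Corollary~\ref{cor:memory}}
Let $0\leq r<k^j$ and $n\geq1$. On input $k^jn+r$, the automaton reads $r$, written with $j$ digits, and then $n$. So the state reached after $r$ determines $(a_{k^jn+r})_{n\geq1}$. Taking the term $n=0$ into account, we see that the number of such states is at least $\rk_{k^j}(\ba)-1$, and Theorem~\ref{thm:rank} applies.

Every word of length $j$ is the beginning of a valid input of length $j+1$. The machines in the last assertion therefore have only $e^{o(j)}$ possible configurations after reading $j$ digits, which is too few. \qed

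\subsection{Proof of Corollary~\ref{cor:trans}}
Since $q<p^{1/4}$, it suffices by Theorem~\ref{thm:rank} to show that $\rk_{p^j}(\ba)=O(q^j)$. Let $0\leq r<p^j$.

(i) Let $\sigma(n)$ be the state reached on the expansion of $n$, read from left to right. Apply the defining recursion $j$ times. For $n\geq1$, the expansion of $p^jn+r$ is that of $q^jn+r'$ followed by a word of length $j$, where this word and $r'\in\{0,\dots,q^j-1\}$ depend only on $r$. So, apart from its first term, each section is a linear combination of the indicator sequences of the sets $\{n:\sigma(q^jn+r')=s\}$, where $s$ runs through the states. There are $O(q^j)$ such sets.

(ii) Applying the defining rule at most $j$ times shows that $(a_{p^jn+r})_n$ is either constant or a section of $\ba$ modulo $q^j$.

(iii) At most $q^j$ sections are nonzero. \qed

\subsection{Proof of Corollary~\ref{cor:digits}}
Let $\ell_1,\dots,\ell_K$ be the digits that occur, and let $S_i$ be the generating series of the positions of $\ell_i$. Apply Theorem~\ref{thm:main} with $B=b$ and $h=\lceil\log b\rceil$. Either $K\geq h$, or $\log b\leq2C(d)K^4\log h$. The bound follows in both cases. \qed

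\subsection{Proof of Corollary~\ref{cor:gaps}}
The number $\xi=\sum_kb^{-n_k}$ is irrational, because the gaps $n_{k+1}-n_k\geq g_k$ are unbounded. Suppose that it is algebraic, of degree $d$. The number $\xi_k=\sum_{i\geq k}b^{n_k-n_i}$ differs from $b^{n_k}\xi$ by an integer. It therefore has degree $d$, and $\log H(\xi_k)=O(n_k)$. Moreover, $\xi_k=S(b^{-g_k})$ for a series $S$ with coefficients in $\{0,1\}$. Since $g_k\leq n_k$, Theorem~\ref{thm:main} applies with $K=1$, $B=b^{g_k}$ and $h=O(n_k)$. It gives $g_k=O(\log n_k)$, contrary to the hypothesis. \qed

\section{Final remarks about the Rank Theorem}\label{sec:final}

For fixed $K$, Theorem~\ref{thm:main} is optimal up to the constant. Moreover, the exponent $4$ cannot be lowered below $1$. To see this, take $\xi=\sqrt2-1$ and $h\geq\max(K^2,3)$, and group the base-$h$ digits of $\xi$ into blocks of length $K$. This gives a representation as in the theorem with $B=h^K$ and $\ell_i=h^{K-i}$, for which $\log B\geq\frac23K\log(Kh)$.

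We end by comparing Theorem~\ref{thm:rank} with the earlier transcendence criteria. In an integer base, the criterion of Q.-K.~Nguyen \cite{Ngu26}, which unifies several recent extensions of Theorem~\ref{thm:AB}, applies only to stammering sequences; see \cite[Proposition~2.1]{Ngu26}. The criteria of \cite{Erd57,BBCP04} give transcendence when, for infinitely many $N$, only $N^{o(1)}$ of the first $N$ digits are nonzero. None of these covers the following sequences, whose sums $\sum a_nb^{-n}$ are transcendental by Theorem~\ref{thm:rank}.

\begin{prop}
There is a sequence $\ba\in\{0,1\}^{\Z_{\geq0}}$ which is not stammering, has $\asymp N^{1/10}$ nonzero terms among its first $N$, and satisfies $\rk_{2^j}(\ba)=O(2^{j/9})$.
\end{prop}

\begin{proof}
Let $\mathcal A$ be the set of integers $n\geq1$ divisible by $2^{\lfloor0.9\log_2n\rfloor}$. It has $\asymp N^{1/10}$ elements up to $N$. Those beyond $2^{10j/9}$ are multiples of $2^j$, so any sequence supported on $\mathcal A$ has $O(2^{j/9})$ nonzero sections modulo $2^j$.

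Let the $a_n$, $n\in\mathcal A$, be independent fair bits, and set $a_n=0$ otherwise. The number of nonzero terms is almost surely as stated. The interval $I_N=[N-N^{0.95},N]$ contains $\gg N^{0.05}$ elements of $\mathcal A$. Fix a shift $s$ with $1\leq s\leq N-N^{0.95}$, and reveal the bits in increasing order. The probability that $a_n=a_{n-s}$ for all $n\in I_N$ is then at most $2^{-cN^{0.05}}$, for an absolute constant $c>0$. These probabilities have a finite sum over $s$ and $N$. By the Borel--Cantelli lemma, $\ba$ is almost surely not stammering.
\end{proof}

\end{document}
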